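\documentclass[10pt]{article}
\usepackage{a4wide,amssymb,amsmath}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{question}[proposition]{Question}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\G{\Gamma}
\def\CC{{\cal C}}
\def\CE{{\cal E}}
\def\CH{{\cal H}}
\def\CS{{\cal S}}
\def\CT{{\cal T}}
\def\GL{{\rm GL}}
\def\ra{\rightarrow}

\begin{document}

\title{A group algebra that is its own quotient ring:\\ a negative answer to a problem of Herstein}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
If a group $G$ is locally finite then every element of its group algebra $KG$ is a unit or a zero divisor, i.e. $KG$ is its own classical quotient ring. Herstein asked whether the converse holds, and in 1974 Formanek proved that it does in characteristic zero. It is shown that the converse fails in every positive characteristic. We construct an infinite, residually finite group $G$ with two generators such that all the matrix rings $M_n(KG)$ are their own classical quotient rings, for every field $K$ that is algebraic over a finite field. Over fields of characteristic zero, the group algebra of the same group has no classical quotient ring. So the existence of the classical quotient ring of a group algebra depends on the ground field. An ingredient of the proof is a criterion for invertibility: a square matrix over the group algebra of a virtually special group over a finite field is invertible iff it is invertible over all finite quotients of the group.

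{\em Key Words: classical quotient ring, largest left quotient ring, Ore condition, group algebra, locally finite group, virtually special group, Dehn filling.}

{\em Mathematics subject classification 2020: 16S34, 16U20, 20C07, 20F50, 20F67.}

$${\bf Contents}$$
\begin{enumerate}
\item Introduction.
\item Units and finite quotients.
\item Quotients of special hyperbolic groups.
\item Zero divisors and finite quotients.
\item A group algebra that is its own quotient ring.
\item Corollaries and examples.
\end{enumerate}
\end{abstract}

\section{Introduction}

The purpose of this paper is to construct an infinite finitely generated group whose group algebras over finite fields have no regular elements other than units.

Throughout, rings have 1; $K$ is a field and $k$ is a finite field; $R^*$ is the group of units of a ring $R$ and $\CC_R$ is its set of regular elements (non-zero-divisors); $Q_{cl}(R)=\CC_R^{-1}R$ is the classical left quotient ring, when it exists.

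\medskip

{\bf Quotient rings of group algebras and Herstein's problem}. Bavula \cite{Bav} showed that every ring $R$ has a largest left Ore set $S_0(R)$ of regular elements, and hence a largest left quotient ring $Q_l(R)=S_0(R)^{-1}R$. Thus
$$R^*\subseteq S_0(R)\subseteq \CC_R .$$
The first inclusion is an equality iff $Q_l(R)=R$, and the second is an equality iff $Q_{cl}(R)$ exists. The starting point of \cite{Bav} is that the second equality is poorly understood.

For group algebras, the problem of when $Q_{cl}(KG)$ exists is Problem 2.1 of Linnell \cite{Lin}. The ring exists if $G$ is elementary amenable with finite subgroups of bounded order \cite{KLM}. It does not exist if $G$ contains a non-abelian free group (Proposition 2.2, \cite{Lin}) or a lamplighter group \cite{LLS}. If $KG$ is a domain then it exists iff $G$ is amenable, by theorems of Tamari and of Bartholdi and Kielak, see \cite{BK}. In each of these results the condition on $G$ is the same for all fields.

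Both inclusions above are equalities if $R=KG$ and $G$ is locally finite, since $R$ is then a directed union of finite dimensional algebras. Herstein \cite{Her} asked whether this is the only way for it to happen. The question is also recorded in Kaplansky's survey \cite{Kap} of 1970.

\medskip

{\it Herstein's problem}. {\em Suppose that every element of $KG$ is a unit or a zero divisor. Is $G$ locally finite?}

\medskip

Such a group is periodic, as $1-g$ is a regular non-unit when $g$ has infinite order. So this is a problem of Burnside type. Formanek \cite{For} proved that the answer is yes in characteristic zero, by summing a convergent geometric series. As far as we know, the case of positive characteristic has remained open. The next theorem is the main result.

\begin{itemize}
\item (Theorem \ref{main}) {\em There is an infinite, residually finite group $G$ with two generators that has the following properties.}
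\begin{enumerate}
\item {\em If $K$ is algebraic over a finite field, $n\geq 1$ and $R=M_n(KG)$ then $\CC_R=R^*$, and so $Q_l(R)=Q_{cl}(R)=R$.}
\item {\em If $K$ has characteristic zero then $Q_{cl}(KG)$ does not exist.}
\end{enumerate}
\end{itemize}

Statement 1 answers Herstein's problem in the negative, with a single group for all primes. Together, the two statements show that the answer to Linnell's problem depends on the field. The group $G$ is amenable but not elementary amenable (Corollary \ref{amen}), and every surjective linear cellular automaton on $G$ with finite alphabet is bijective (Corollary \ref{ca}). We do not claim that $KG$ is an algebraic algebra, see Question \ref{alg}.

\medskip

{\bf The method of proof}. The group $G$ is the direct limit of a sequence of epimorphisms between virtually special hyperbolic groups $\G$. A non-invertible matrix $s$ over $k\G$ is turned into a zero divisor in three steps.

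\begin{itemize}
\item (Theorem \ref{units}) {\em The matrix $s$ is non-invertible over some finite quotient of $\G$.} So the equation $sc=0$ has a nonzero periodic solution $c:\G\ra k^n$.
\item (Proposition \ref{cut} and Lemma \ref{null}) {\em In characteristic $p$, there are so many periodic solutions that one of them vanishes along a family of walls.} Each piece of its support then lies in finitely many cosets of a conjugate of a quasiconvex subgroup $V$ of infinite index.
\item (Proposition \ref{kill}) {\em The subgroup $V$ becomes finite in a quotient of $\G$ that is again non-elementary, hyperbolic and virtually special.} In this quotient, each piece of $c$ is a solution with finite support.
\end{itemize}

The third step rests on the Malnormal Special Quotient Theorem of Wise \cite{Wise} and on the Dehn filling theorems of Osin \cite{Os07} and of Agol, Groves and Manning \cite{Agol, AGM09}. The induction on height used there is due to the last three authors; we only check that the quotient stays non-elementary. Olshanskii and Osin \cite{OO} built infinite periodic groups as limits of large groups by keeping more and more finite quotients, and our limit is organized in the same way.

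\medskip

{\bf Notation}:
\begin{itemize}
\item a matrix $s\in M_n(K\G)$ is written as $s=\sum_g s_gg$ with $s_g\in M_n(K)$, and its {\em support} is the set $\{g\,|\,s_g\neq 0\}$;
\item $s$ acts on functions $c:\G\ra K^n$ by the rule $(sc)(g)=\sum_x s_xc(x^{-1}g)$, and the functions with finite support form the module of columns $(K\G)^n$;
\item for a subgroup $H$ of finite index in $\G$, $\nu(s,H)$ is the dimension of the kernel (equivalently, of the cokernel) of $s$ on $K[\G/H]^n$. Comparing cokernels, we see that
\begin{equation}\label{mono}
\nu(s,H')\geq \nu(s,H)\quad {\rm if}\;\; H'\subseteq H.
\end{equation}
\end{itemize}

\section{Units and finite quotients}

In this section, the following theorem is proved. A {\em right-angled Artin group} is a group given by finitely many generators and by relations saying that certain pairs of the generators commute.

\begin{theorem}\label{units}
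Let $k$ be a finite field and $\G$ be a group with a subgroup of finite index that embeds in a right-angled Artin group. A matrix $s\in M_n(k\G)$ is invertible iff its image in $M_n(k[\G/\G'])$ is invertible for every normal subgroup $\G'$ of finite index.
\end{theorem}

We expand $s^{-1}$ as a series and then bound the lengths of the group elements that occur in it. Three lemmas are needed.

\medskip

{\bf Series}. Let $A$ be a right-angled Artin group and $\gamma_j=\gamma_j(A)$ be its lower central series. The factors $\gamma_j/\gamma_{j+1}$ are torsion-free and $\bigcap_j\gamma_j=1$, \cite{DK}. Order each factor, and order $A$ and the groups $N_j:=A/\gamma_j$ lexicographically. These orders are invariant on both sides and the maps $A\ra N_j$ are non-decreasing. In particular, $kA$ is a domain.

For a ring $D$, let $D((A))$ be the ring of series $\sum a_gg$, $a_g\in D$, with well-ordered support, where the coefficients commute with $A$. It is a division ring if $D$ is. This is a consequence of Neumann's Lemma \cite{Neu}: the products of elements of a well-ordered set of positive elements form a well-ordered set, and each product arises in only finitely many ways. The idea of the next lemma is due to Eizenbud and Lichtman \cite{EL}.

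\begin{lemma}\label{approx}
Let $D$ be a division ring and $u$ be a rectangular matrix over the group ring $D[A]$. If the columns of $u$ are right linearly independent (resp. dependent) over $D((A))$ then, for all large $j$, so are their images over $D((N_j))$.
\end{lemma}

{\it Proof}. Let $\CS_j$ be the set of series whose support meets each coset of $\gamma_j$ in a finite set. The image in $N_j$ of a well-ordered subset of $A$ is well-ordered. Hence $\CS_j$ is a subring of $D((A))$, and summation over cosets is a ring homomorphism $\pi_j:\CS_j\ra D((N_j))$. Clearly, $\CS_j\subseteq\CS_{j+1}$. Put $\CS:=\bigcup_j\CS_j$.

Let $0\neq f\in\CS$ and let $ag$ be its least term. For all large $j$, $g$ is the only element of the support of $f$ in $g\gamma_j$. Then $\pi_j(f)\neq 0$ and $f=ag(1-f')$, where $f'\in\CS_j$ and the support of $f'$ has strictly positive image in $N_j$. By Neumann's Lemma for $N_j$, $\sum_{m\geq 0}f'^m\in\CS_j$. So $\CS$ is a division ring.

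By Gaussian elimination, $u$ has the same rank over $\CS$ and over $D((A))$. If the columns are independent then $u$ has a left inverse over $\CS$. If they are dependent then $u$ kills a nonzero column over $\CS$. In both cases, apply $\pi_j$ for large $j$. $\Box$

\begin{lemma}\label{degree}
Let $D$ be a division ring, $z$ be a central variable and $u\in\GL_m(D[z^{\pm1}])$. If all the exponents of $z$ in $u$ lie in $[-e,e]$ then those in $u^{-1}$ lie in $[-2em,2em]$.
\end{lemma}

{\it Proof}. The matrix $w:=z^eu$ is polynomial of degree $\leq 2e$. For $r\geq 2e$, it embeds the space of columns of degree $\leq r-2e$ into the space of columns of degree $\leq r$. So $D[z]^m/wD[z]^m$ has dimension $\leq 2em$ over $D$. Each of its elements is killed by a power of $z$, since $w$ is invertible over $D[z^{\pm 1}]$. Hence it is killed by $z^{2em}$, i.e. the matrix $z^{2em}w^{-1}$ is polynomial. This gives the lower bound. To obtain the upper bound, replace $z$ by $z^{-1}$. $\Box$

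\medskip

{\bf A representation that measures length}. For each $g\in A$, fix a shortest word representing it. For a standard generator $v$, let $\ell_v(g)$ be the number of letters $v^{\pm1}$ in this word.

\begin{lemma}\label{rep}
Let $|k|\geq 3$ and $v$ be a standard generator of $A$. There are a right-angled Artin group $B$ and a homomorphism $\rho:A\ra\GL_2(kB[z^{\pm1}])$ such that, for all $g\in A$, the exponents of $z$ in $\rho(g)$ lie in $[-\ell_v(g),\ell_v(g)]$ and the coefficient of $z^{\ell_v(g)}$ is nonzero.
\end{lemma}

{\it Proof}. Let $A'$ be the subgroup generated by the other standard generators, and $C$ be the subgroup generated by those of them that commute with $v$. Then $A=\langle A',v\,|\,[v,C]=1\rangle$. The double $B:=A'*_CA'$ is a right-angled Artin group. The two embeddings $\iota_1,\iota_2:A'\ra B$ agree exactly on $C$.

Choose $U\in\GL_2(k)$ with no zero entries. Then $U^{-1}$ has no zero entries either. Put
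$$\rho(v):={\rm diag}(z,z^{-1}),\qquad \rho(g):=U^{-1}{\rm diag}(\iota_1(g),\iota_2(g))\,U\quad (g\in A').$$
For $g\in C$ the matrix $\rho(g)$ is scalar, so $\rho$ is a homomorphism. For $g\in A'$, the $(a,b)$-entry of $\rho(g)$ is $\alpha\iota_1(g)+\beta\iota_2(g)$ where $\alpha,\beta\in k^*$ and $\alpha+\beta=\delta_{ab}$. So the diagonal entries are nonzero, and the other two are nonzero if $g\notin C$.

Write the shortest word for $g\in A$ as $g_0v^{\varepsilon_1}g_1\cdots v^{\varepsilon_l}g_l$ where $l=\ell_v(g)$, $g_i\in A'$ and $\varepsilon_i=\pm1$. If $\varepsilon_i\neq\varepsilon_{i+1}$ then $g_i\notin C$, since otherwise the word could be shortened. Put $E_1:={\rm diag}(1,0)$ and $E_{-1}:={\rm diag}(0,1)$. The exponents in $\rho(g)$ lie in $[-l,l]$, and the coefficient of $z^l$ is
$$\rho(g_0)E_{\varepsilon_1}\rho(g_1)\cdots E_{\varepsilon_l}\rho(g_l).$$
It is nonzero because each $E_{\varepsilon_i}\rho(g_i)E_{\varepsilon_{i+1}}$ is nonzero, $kB$ is a domain, and $\rho(g_0)$, $\rho(g_l)$ are invertible. $\Box$

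\medskip

{\it Proof of Theorem \ref{units}}. Suppose that $s$ is invertible over all finite quotients. We have to show that $s$ is invertible. A finite extension of $k$ changes neither property, so let $|k|\geq3$.

{\em Step 1: we may assume that $\G=A$}. Let $\G_0\subseteq A$ have finite index in $\G$. The module $(k\G)^n$ is a free right $k\G_0$-module of finite rank, and $s$ acts on it by a square matrix $u$ over $k\G_0$. The kernel of a homomorphism from $A$ to a finite group $P$ contains a subgroup $\G'\subseteq\G_0$ that is normal and of finite index in $\G$. By the assumption, $u$ is invertible over $k[\G_0/\G']$, hence over $kP$. If the theorem holds for $A$ then $u$ is invertible over $kA$. Applying the $k\G_0$-bimodule projection $kA\ra k\G_0$, we see that $u$ is invertible over $k\G_0$. Then $s$ is invertible.

{\em Step 2: if $N$ is a finitely generated nilpotent group and $\psi:A\ra\GL_m(kN)$ is a homomorphism then $\psi(s)\in M_{mn}(kN)$ is invertible}. Suppose not. As $kN$ is Noetherian, the cokernel of $\psi(s)$ is nonzero, and so it has a simple factor module. Simple $kN$-modules are finite, by a theorem of P. Hall \cite{Hall}. Hence $\psi(s)$ is not invertible over some finite factor ring $kN/I$. But the map $kA\ra M_m(kN/I)$ factors through the group algebra of a finite quotient of $A$, a contradiction.

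In particular, $s$ is invertible over every $kN_j$. By Lemma \ref{approx}, it has an inverse
$$s^{-1}=\sum_{g\in A}c_gg,\qquad c_g\in M_n(k),$$
over $k((A))$. Let $e$ bound the lengths of the elements in the support of $s$.

{\em Step 3: if $c_g\neq0$ then $\ell_v(g)\leq 4en$ for every standard generator $v$}. Take $B$ and $\rho$ from Lemma \ref{rep} and fix $i\geq 1$. Let $D$ be the quotient division ring of the Noetherian domain $k[B/\gamma_i(B)]$, and let $\rho_i:A\ra\GL_2(D[z^{\pm1}])$ be induced by $\rho$. The matrices
$$\sigma:=\sum_g\big(s_g\otimes\rho_i(g)\big)g\qquad{\rm and}\qquad\tau:=\sum_g\big(c_g\otimes\rho_i(g)\big)g$$
of size $2n$ are mutually inverse over the ring $D[z^{\pm1}]((A))$. This ring contains $D((A))[z^{\pm1}]$.

Let $b$ be a column of the identity matrix. Consider the equation
$$\sigma x=b,\qquad x=\sum_{|r|\leq 4en}x_rz^r .$$
Comparing the coefficients of the powers of $z$, we obtain a finite linear system for the $x_r$ with coefficients in $D[A]$. The columns of its coefficient matrix are independent over $D((A))$, since $\tau\sigma=1$.

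By Step 2 for the group $N_j\times B/\gamma_i(B)\times\langle z\rangle$, the image of $\sigma$ is invertible over $D((N_j))[z^{\pm1}]$. By Lemma \ref{degree}, the system is solvable over $D((N_j))$. So the columns of its augmented matrix are dependent over $D((N_j))$ for every $j$. By Lemma \ref{approx}, they are dependent over $D((A))$. Therefore the system has a solution over $D((A))$, and this solution is $x=\tau b$.

Thus $c_g\otimes\rho_i(g)$ has degree $\leq 4en$ in $z$, for all $g$ and $i$. For a given $g$ and large $i$, the coefficient of $z^{\ell_v(g)}$ in $\rho_i(g)$ is nonzero, since $\bigcap_i\gamma_i(B)=1$. This proves Step 3.

By Step 3, the support of $s^{-1}$ is finite, i.e. $s^{-1}\in M_n(kA)$. $\Box$

\section{Quotients of special hyperbolic groups}

In this section, we recall the results on hyperbolic groups that we use, and deduce from them Proposition \ref{kill}.

A group is {\em virtually special} if it has a subgroup of finite index that is the fundamental group of a compact special cube complex \cite{HW}. Let $\CH$ be the class of virtually special word-hyperbolic groups that are {\em non-elementary}, i.e. not virtually cyclic. It contains the free group of rank 2. Every $\G\in\CH$ has the following properties.

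\begin{itemize}
\item[(H1)] A subgroup of finite index of $\G$ embeds in a right-angled Artin group. Every quasiconvex subgroup of $\G$ is {\em separable}, i.e. it is an intersection of subgroups of finite index. In particular, $\G$ is residually finite, \cite{HW}.
\item[(H2)] A subgroup of finite index of $\G$ splits non-trivially, as an amalgam or an HNN extension, over a quasiconvex subgroup. (Cut a compact special cube complex along hyperplanes until the first non-trivial splitting appears; see \cite{Wise}.)
\item[(H3)] In a splitting of a subgroup of finite index of $\G$ over a quasiconvex subgroup, the vertex groups are quasiconvex (Proposition 1.2, \cite{Bow98}).
\end{itemize}

{\bf Dehn fillings}. The {\em height} of a subgroup $V$ of $\G$ is the largest $h$ for which there are distinct cosets $g_1V,\ldots,g_hV$ such that $\bigcap_ig_iVg_i^{-1}$ is infinite. Finite subgroups have height 0. Quasiconvex subgroups of hyperbolic groups have finite height \cite{GMRS}.

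By a {\em peripheral family} in a hyperbolic group $\G$ we mean a family $P_1,\ldots,P_m$ of infinite quasiconvex subgroups such that $P_i\cap gP_jg^{-1}$ is finite unless $i=j$ and $g\in P_i$. Then $\G$ is hyperbolic relative to the family (Theorem 7.11, \cite{Bow12}). Given normal subgroups $Y_i$ of finite index in $P_i$, the {\em filling} $\overline{\G}$ is the quotient of $\G$ by the normal closure of $\bigcup_iY_i$. A bar denotes the image in $\overline{\G}$.

We say that a statement holds {\em for all deep fillings} if there are subgroups $P_i'$ of finite index in $P_i$ and a finite set $X\subseteq\G\setminus\{1\}$ such that it holds whenever $Y_i\subseteq P_i'$ and $Y_i\cap X=\emptyset$ for all $i$. Finitely many such statements hold simultaneously for all deep fillings.

\begin{theorem}\label{fill}
Let $\G\in\CH$.
\begin{enumerate}
\item {\rm (Wise \cite{Wise}; see also \cite{AGM16})} For every peripheral family and all deep fillings, $\overline{\G}$ is hyperbolic and virtually special.
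\item {\rm (Osin \cite{Os06, Os07})} For every peripheral family of subgroups of infinite index and all deep fillings, $\overline{\G}$ is not virtually cyclic.
\item {\rm (Agol, Groves and Manning, Appendix to \cite{Agol}; the torsion-free case is in \cite{AGM09})} Let $V$ be an infinite quasiconvex subgroup of $\G$. There is a peripheral family, with $P_i\cap V$ of finite index in $P_i$ for all $i$, that has the following property. For each $g\in\G\setminus V$ and all deep fillings, $\overline{V}$ is quasiconvex in $\overline{\G}$, the height of $\overline{V}$ is less than the height of $V$, and $\overline{g}\notin\overline{V}$.
\end{enumerate}
\end{theorem}

{\it Remark}. Statement 2 is obtained as follows. By \cite{Os06}, applied twice, two infinite virtually cyclic subgroups $E'$, $E''$ can be added to the family so that $\G$ stays relatively hyperbolic. Apply Theorem 1.1 of \cite{Os07} with trivial filling kernels in $E'$ and $E''$. For all deep fillings, $E'$ and $E''$ embed in $\overline{\G}$ as distinct peripheral subgroups. So $\overline{\G}$ has two infinite subgroups with finite intersection, and it is not virtually cyclic.

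Statement 3 is the inductive step in the proof of Theorem A.1 of \cite{Agol}, and the family is the peripheral structure induced by $V$. It is formulated there for sufficiently long, peripherally finite {\em $V$-fillings}. The last condition says that $xY_ix^{-1}\subseteq V$ whenever $V\cap xP_ix^{-1}$ is infinite. For the induced structure, such an intersection has finite index in $xP_ix^{-1}$, and such elements $x$ lie in finitely many double cosets $VxP_i$. So the condition is ensured by the choice of the subgroups $P_i'$.

\begin{proposition}\label{kill}
Let $\G\in\CH$, $V$ be a quasiconvex subgroup of infinite index, and $\Lambda$ be a normal subgroup of finite index. There is an epimorphism from $\G$ onto a group in $\CH$ such that its kernel lies in $\Lambda$ and the image of $V$ is finite.
\end{proposition}

{\it Proof}. We use induction on the height $h$ of $V$. If $h=0$, take the identity map. Let $h\geq1$ and choose distinct cosets $g_1V,\ldots,g_hV$. Take the family of Theorem \ref{fill}.(3). Its members have infinite index in $\G$, because $V$ has. By Theorem \ref{fill}, for all deep fillings, $\overline{\G}\in\CH$, the subgroup $\overline{V}$ is quasiconvex of height $<h$, and the cosets $\overline{g}_i\overline{V}$ are distinct. Since $\G$ is residually finite, there is such a filling with all $Y_i\subseteq\Lambda$. Its kernel lies in $\Lambda$.

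If $\overline{V}$ had finite index in the infinite group $\overline{\G}$ then its height would be equal to its index, which is at least $h$. So $\overline{V}$ has infinite index. It remains to apply the induction hypothesis to $\overline{\G}$, $\overline{V}$ and $\overline{\Lambda}$. $\Box$

\section{Zero divisors and finite quotients}

In this section, we show that a matrix with sufficiently many periodic solutions becomes a zero divisor once a suitable quasiconvex subgroup is made finite (Proposition \ref{cut}). Two lower bounds for the number of periodic solutions are then given (Lemma \ref{null}). The important point in the next proposition is that the number $L$ does not depend on $q$.

\begin{proposition}\label{cut}
Let $\G\in\CH$, $\G'$ be a subgroup of finite index and $S$ be a finite subset of $\G$. There are a subgroup $\G_1\subseteq\G'$ of finite index, an epimorphism $\varphi:\G_1\ra\Z^2$ and a natural number $L$ such that the following hold for every $q\geq1$, where $H_q:=\varphi^{-1}(q\Z^2)$.
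\begin{enumerate}
\item The group $H_q$ maps onto a free group of rank $>q^2$.
\item There is a quasiconvex subgroup $V_q$ of infinite index in $\G$ with the following property. Let $\pi:\G\ra G$ be an epimorphism such that $\ker(\pi)\subseteq H_q$ and $\pi(V_q)$ is finite. Let $K$ be any field, and let $s\in M_n(K\G)$ have support in $S$ and satisfy $\nu(s,H_q)>nL$. Then $\pi(s)$ kills a nonzero element of $(KG)^n$.
\end{enumerate}
\end{proposition}

{\it Proof}. {\em Step 1: the groups $\G_1$ and $H_q$}. By (H2), a subgroup $\G_0$ of finite index splits non-trivially over a quasiconvex subgroup. Let $T$ be the Bass--Serre tree \cite{Serre}. The group $\G_0$ acts on $T$ without inversions, and all vertices have valency $\geq2$. If $T$ were a line then the edge group would be normal of infinite index in $\G_0$. Having finite height, it would be finite, and $\G$ would be virtually cyclic. So some vertex has valency $\geq3$.

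Choose a vertex in each $\G_0$-orbit, and choose two oriented edges leaving it, or three if possible. The edge stabilizers are separable, by (H1). So there is a normal subgroup $\G_1$ of finite index in $\G_0$, contained in $\G'$, such that the edges chosen at each vertex lie in distinct $\G_1$-orbits. As $\G_1$ is normal in $\G_0$, all the vertices of the finite graph $\G_1\backslash T$ have valency $\geq2$, and one has valency $\geq3$. Hence this graph has negative Euler characteristic, and its fundamental group is free of rank $\geq2$.

This free group is the quotient of $\G_1$ by the subgroup generated by the vertex stabilizers. So there is an epimorphism $\varphi:\G_1\ra\Z^2$ that kills all vertex stabilizers. The group $\G_1/H_q\simeq(\Z/q\Z)^2$ acts freely on the graph $H_q\backslash T$, which therefore has Euler characteristic $\leq-q^2$. The group $H_q$ maps onto the fundamental group of this graph, and statement 1 follows.

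{\em Step 2: the group $V_q$}. Choose an edge $\epsilon$ of $T$ whose image does not separate $H_q\backslash T$. Remove from $T$ the open edges of the orbit $H_q\epsilon$, and call the components of what remains {\em regions}. The group $H_q$ permutes the regions transitively. Let $V_q$ be the stabilizer in $H_q$ of one of them. Collapsing each region to a point, we see that $H_q$ is an HNN extension of $V_q$ over the stabilizer of $\epsilon$. So $V_q$ has infinite index, and it is quasiconvex by (H3).

{\em Step 3: the number $L$}. Fix a vertex $o$ of $T$ and a set $\CT$ of representatives of the left cosets of $\G_1$ in $\G$. Define $f:\G\ra T$ by $f(ah):=h^{-1}o$ where $a\in\CT$ and $h\in\G_1$. Then
\begin{equation}\label{equiv}
f(gh)=h^{-1}f(g)\qquad(g\in\G,\;h\in\G_1).
\end{equation}
Let $\Sigma:=S^{-1}S$, and let $\CE$ be the finite set of edges lying on the segments $[f(a),f(ta)]$ where $a\in\CT$ and $t\in\Sigma$. Put $L:=|\CT|\cdot|\CE|$.

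Call a coset $ahH_q$, and each of its elements, {\em blocked} if the set of edges $hH_q\epsilon$ meets $\CE$. The stabilizer of $\epsilon$ in $\G_1$ lies in $H_q$, so distinct cosets $hH_q$ give disjoint sets $hH_q\epsilon$. Hence at most $L$ cosets in $\G/H_q$ are blocked.

{\em Step 4: connected sets without blocked elements}. Join $g\in\G$ to $tg$ for all $t\in\Sigma$. We claim that a connected set $Z\subseteq\G$ without blocked elements lies in finitely many left cosets of a conjugate of $V_q$.

If $g=ah$ is not blocked then the segment $[f(g),f(tg)]=h^{-1}[f(a),f(ta)]$ contains no edge of $H_q\epsilon$. So $f(Z)$ lies in a single region. If $g$ and $gh$ belong to $Z$, where $h\in H_q$, then $h$ stabilizes this region, by (\ref{equiv}). Since $\G/H_q$ is finite, the claim follows.

{\em Step 5: the zero divisor}. As $\nu(s,H_q)>nL$, there is a nonzero function $c:\G/H_q\ra K^n$ such that $sc=0$ and $c$ vanishes on all the blocked cosets. We regard $c$ as a function on $\G$. Since $\ker(\pi)\subseteq H_q$, it is also a function on $G$, and
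\begin{equation}\label{sol}
\sum_{x\in S}s_x\,c(\pi(x)^{-1}g)=0\qquad(g\in G).
\end{equation}
Join $g\in G$ to $\pi(t)g$ for all $t\in\Sigma$, and let $Z'$ be a connected component of the support of $c$ in $G$. Paths in $Z'$ lift to paths in the support of $c$ in $\G$. So $Z'=\pi(Z)$ for a connected set $Z$ without blocked elements. By Step 4 and the finiteness of $\pi(V_q)$, the set $Z'$ is finite.

For each $g$, the points $\pi(x)^{-1}g$ in (\ref{sol}) at which $c$ is nonzero are joined to one another. So either all or none of them lie in $Z'$. Therefore the function that is equal to $c$ on $Z'$ and to zero elsewhere also satisfies (\ref{sol}). It is the required element of $(KG)^n$. $\Box$

\begin{lemma}\label{null}
Keep the notation of Proposition \ref{cut}.
\begin{enumerate}
\item Let $K$ have characteristic $p>0$, $s\in M_n(K\G)$ and $\nu(s,\G')>0$. If $p^r$ divides $q$ then $\nu(s,H_q)\geq p^r$.
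\item Let $K$ be any field, $x_1,\ldots,x_d$ generate $\G$, and $\Delta$ belong to the augmentation ideal of $K\G$. If $t\in K\G$ and $(x_i-1)t\in\Delta K\G$ for all $i$ then $\nu(t,H_q)\geq q^2/d$.
\end{enumerate}
\end{lemma}

{\it Proof}. 1. By (\ref{mono}), we may assume that $q=p^r$, and we have $\nu(s,\G_1)>0$. The space $K[\G/H_q]^n$ is a free right module, of some finite rank $m$, over the ring
$$C:=K[\G_1/H_q]\simeq K[x,y]/(x^q,y^q).$$
The matrix $s$ acts on it by some $u\in M_m(C)$. Let $J:=(x,y)$. Since $\nu(s,\G_1)>0$, there is $0\neq w\in K^m$ such that all the entries of $uw$ lie in $J$. Hence, acting on $(C/J^q)^m$, the matrix $u$ kills the space $w\cdot(J^{q-1}/J^q)$, which has dimension $q$. So the cokernel of $u$ on $(C/J^q)^m$ has dimension $\geq q$. It is a factor space of the cokernel of $u$ on $C^m$.

2. Let $R:=K\G$, $\omega$ be its augmentation ideal and $M:=K[\G/H_q]$. By Shapiro's Lemma, there is an exact sequence
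$$0\ra H_1(H_q,K)\ra\omega\otimes_RM\ra M\ra K\ra0 .$$
By Proposition \ref{cut}.(1), $\dim(\omega\otimes_RM)\geq\dim M+q^2$. Since the module $\Delta R$ is cyclic,
$$\dim\big((\omega/\Delta R)\otimes_RM\big)\geq q^2 .$$
The right module $\omega/\Delta R$ is generated by the $d$ elements $x_i-1$, and each of them is killed by $t$. So it is a factor module of $(R/tR)^d$, and the last dimension is at most $d\cdot\dim(M/tM)=d\cdot\nu(t,H_q)$. $\Box$

\section{A group algebra that is its own quotient ring}

In this section, the main theorem is proved. The statement given in the Introduction is the case where $\G$ is free of rank 2.

\begin{theorem}\label{main}
Every group $\G\in\CH$ has an infinite, residually finite factor group $G$ with the following properties.
\begin{enumerate}
\item Let $K$ be algebraic over a finite field, $n\geq1$ and $R=M_n(KG)$. Then every non-unit of $R$ is both a left and a right zero divisor. So $R^*=S_0(R)=\CC_R$ and $Q_l(R)=Q_{cl}(R)=R$.
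\item Let $K$ have characteristic zero. Then the regular elements of $KG$ form neither a left nor a right Ore set. So $Q_{cl}(KG)$ does not exist.
\end{enumerate}
\end{theorem}

{\it Proof}. {\em Step 1: the construction}. Fix generators $x_1,\ldots,x_d$ of $\G$, and use the same letters for their images. We define epimorphisms $\G=G_1\ra G_2\ra\cdots$ between groups in $\CH$, together with normal subgroups $W_j$ of finite index in $G_j$. Put $W_1:=G_1$.

Suppose that $G_j$ and $W_j$ are defined. Let $U_j$ be the set of elements of length $\leq j$ in $G_j$. Choose a normal subgroup $\G'\subseteq W_j$ of finite index in $G_j$ such that
\begin{itemize}
\item[(a)] $\G'\cap U_j=\{1\}$;
\item[(b)] $\nu(s,\G')>0$ for every field $k$ with $|k|\leq j$, every $n\leq j$, and every non-invertible $s\in M_n(kG_j)$ with support in $U_j$.
\end{itemize}
There are only finitely many matrices in (b), so this is possible by (H1), Theorem \ref{units} and (\ref{mono}).

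Apply Proposition \ref{cut} to $G_j$, $\G'$ and $S=U_j$. Let $L_j$ be the resulting number $L$. Choose $q=q_j$ such that
\begin{itemize}
\item[(c)] $q^2>dL_j$ and, for every prime $p\leq j$, the number $q$ is divisible by a power of $p$ greater than $jL_j$.
\end{itemize}
Put $H(j):=H_q$ and $V(j):=V_q$. Let $\Lambda_j$ be the largest normal subgroup of $G_j$ contained in $H(j)$; it has finite index. By Proposition \ref{kill}, there is an epimorphism $G_j\ra G_{j+1}\in\CH$ such that its kernel lies in $\Lambda_j$ and the image of $V(j)$ is finite. Let $W_{j+1}$ be the image of $\Lambda_j$.

Let $G$ be the direct limit of the groups $G_j$ and $\pi_j:G_j\ra G$ be the natural maps. The preimage of $W_{j+1}$ in $G_j$ is $\Lambda_j$, and $\Lambda_{j+1}\subseteq W_{j+1}$. By induction on $l-j$, the kernel of $G_j\ra G_l$ lies in $\Lambda_j$ for all $l>j$. Therefore, for all $j$,
\begin{equation}\label{lim}
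\ker(\pi_j)\subseteq\Lambda_j\subseteq H(j)\qquad{\rm and}\qquad\pi_j(V(j))\;\;{\rm is\;finite}.
\end{equation}
So Proposition \ref{cut}.(2) applies to every $\pi_j$.

{\em Step 2: $G$ is infinite and residually finite}. By (\ref{lim}), the finite group $G_j/\Lambda_j$ is a quotient of $G$. By (a), every non-identity element of $U_j$ has non-trivial image in it. So $G$ is residually finite. Moreover, the elements of length $\leq j$ in $G_{2j}$ have distinct images in $G$. There are more than $j$ of them, since $G_{2j}$ is infinite. So $G$ is infinite.

{\em Step 3: statement 1}. Let $s\in M_n(KG)$ be non-invertible. Its coefficients lie in a finite subfield $k$ of $K$. Take $j\geq\max\{n,|k|\}$ so large that $s=\pi_j(\widetilde{s})$ for some $\widetilde{s}\in M_n(kG_j)$ with support in $U_j$. The matrix $\widetilde{s}$ is non-invertible. By (b), (c) and Lemma \ref{null}.(1),
$$\nu(\widetilde{s},H(j))>jL_j\geq nL_j .$$
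By Proposition \ref{cut}.(2), $s$ kills a nonzero column. So $sa=0$ for some $0\neq a\in R$. Transposition together with $g\mapsto g^{-1}$ defines an anti-automorphism of $R$. Applying what we have just proved to the image of $s$, we obtain $0\neq b\in R$ with $bs=0$.

{\em Step 4: statement 2}. In view of the same anti-automorphism, it suffices to treat the right Ore condition. Let
$$\Delta:=\sum_{i=1}^d(2-x_i-x_i^{-1}).$$
For $c\in\Q G$, we have $\langle\Delta c,c\rangle=\sum_i\|x_ic-c\|^2$ with respect to the standard inner product. So $\Delta c=0$ implies that $c$ is constant on the infinite group $G$, i.e. $c=0$. Using a basis of $K$ over $\Q$ and the anti-automorphism, we see that $\Delta$ is regular in $KG$.

Suppose that the right Ore condition holds. Applying it $d$ times, we find a regular element $t\in KG$ and elements $c_i\in KG$ such that $(x_i-1)t=\Delta c_i$ for all $i$. Lift $t$ and the $c_i$ to $KG_1$. For large $j$, the same equalities hold in $KG_j$, and the image $\widetilde{t}\in KG_j$ of the lift of $t$ has support in $U_j$. By Lemma \ref{null}.(2) and (c),
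$$\nu(\widetilde{t},H(j))\geq q_j^2/d>L_j .$$
By Proposition \ref{cut}.(2), $t$ is a zero divisor in $KG$, a contradiction. $\Box$

\section{Corollaries and examples}

In this section, $G$ is a group as in Theorem \ref{main}. We record some of its properties and show that the hypotheses on the field cannot simply be dropped from the proofs.

\begin{corollary}\label{amen}
The group $G$ is periodic and amenable. It is not elementary amenable.
\end{corollary}

{\it Proof}. For $g\in G$, the element $1-g\in\F_2G$ is not a unit. So it is a zero divisor, and $g$ has finite order.

Bartholdi \cite{BK} proved that, for a non-amenable group $G$, there are a finite field $k$ and a matrix in some $M_n(kG)$ that has a zero row and is injective on $(kG)^n$. Such a matrix is excluded by Theorem \ref{main}.(1). So $G$ is amenable.

Periodic elementary amenable groups are locally finite \cite{Chou}, and $G$ is not. $\Box$

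\medskip

The {\em linear cellular automata} on $G$ with alphabet $k^n$ are the maps $c\mapsto sc$ on the space of all functions $G\ra k^n$, where $s\in M_n(kG)$; see \cite{CC}. On a group with an element $g$ of infinite order, the automaton $1-g$ is surjective and not injective. Although $G$ is infinite and finitely generated, it carries no linear automaton of this kind over a finite field.

\begin{corollary}\label{ca}
Let $k$ be a finite field. Every surjective linear cellular automaton on $G$ with alphabet $k^n$ is bijective.
\end{corollary}

{\it Proof}. If $bs=0$ with $b\in M_n(kG)$ then $b$ kills the image of the automaton $s$, and so $b=0$. By Theorem \ref{main}.(1), $s$ is invertible. $\Box$

\medskip

{\it Example}. Let $K$ be a field that is not algebraic over a finite field. Then some $\lambda\in K^*$ is not a root of unity. For the infinite cyclic group $\langle g\rangle$, the element $g-\lambda$ is invertible over every finite quotient, but it is not a unit of $K\langle g\rangle$. So Theorem \ref{units} holds exactly over the algebraic extensions of finite fields.

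\medskip

{\it Example}. Let $K$ have characteristic $p$ and contain an element $z$ that is transcendental over $\F_p$. For any group $H$ and any $a\in\F_pH$, the element $1-za$ is regular in $KH$. If it is a unit then its inverse lies in $\F_p(z)H$ and is equal to $\sum_{i\geq 0} z^ia^i$. Then all the powers of $a$ are supported in one finite set, and $a$ is algebraic. So the equality $Q_{cl}(KH)=KH$ forces the algebra $\F_pH$ to be algebraic.

\medskip

Thus Herstein's problem has a positive answer in characteristic zero \cite{For} and a negative answer over all algebraic extensions of finite fields. A counterexample over one of the remaining fields would also answer the following well-known case of the Kurosh problem, which is not settled here.

\begin{question}\label{alg}
Is there an infinite finitely generated group $H$ such that the algebra $\F_pH$ is algebraic?
\end{question}

\begin{thebibliography}{99}

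\bibitem{Agol} I. Agol, The virtual Haken conjecture (with an appendix by I. Agol, D. Groves and J. Manning), {\em Doc. Math.} {\bf 18} (2013), 1045--1087.

\bibitem{AGM09} I. Agol, D. Groves and J. F. Manning, Residual finiteness, QCERF and fillings of hyperbolic groups, {\em Geom. Topol.} {\bf 13} (2009), 1043--1073.

\bibitem{AGM16} I. Agol, D. Groves and J. F. Manning, An alternate proof of Wise's Malnormal Special Quotient Theorem, {\em Forum Math. Pi} {\bf 4} (2016), e1.

\bibitem{BK} L. Bartholdi, Amenability of groups is characterized by Myhill's Theorem (with an appendix by D. Kielak), {\em J. Eur. Math. Soc.} {\bf 21} (2019), 3191--3197; arXiv:1605.09133.

\bibitem{Bav} V. V. Bavula, The largest left quotient ring of a ring, arXiv:1101.5107.

\bibitem{Bow98} B. H. Bowditch, Cut points and canonical splittings of hyperbolic groups, {\em Acta Math.} {\bf 180} (1998), 145--186.

\bibitem{Bow12} B. H. Bowditch, Relatively hyperbolic groups, {\em Internat. J. Algebra Comput.} {\bf 22} (2012), 1250016.

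\bibitem{CC} T. Ceccherini-Silberstein and M. Coornaert, {\em Cellular Automata and Groups}, Springer, 2010.

\bibitem{Chou} C. Chou, Elementary amenable groups, {\em Illinois J. Math.} {\bf 24} (1980), 396--407.

\bibitem{DK} G. Duchamp and D. Krob, The lower central series of the free partially commutative group, {\em Semigroup Forum} {\bf 45} (1992), 385--394.

\bibitem{EL} A. Eizenbud and A. I. Lichtman, On embedding of group rings of residually torsion free nilpotent groups into skew fields, {\em Trans. Amer. Math. Soc.} {\bf 299} (1987), 373--386.

\bibitem{For} E. Formanek, A problem of Herstein on group rings, {\em Canad. Math. Bull.} {\bf 17} (1974), 201--202.

\bibitem{GMRS} R. Gitik, M. Mitra, E. Rips and M. Sageev, Widths of subgroups, {\em Trans. Amer. Math. Soc.} {\bf 350} (1998), 321--329.

\bibitem{HW} F. Haglund and D. T. Wise, Special cube complexes, {\em Geom. Funct. Anal.} {\bf 17} (2008), 1551--1620.

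\bibitem{Hall} P. Hall, On the finiteness of certain soluble groups, {\em Proc. London Math. Soc.} (3) {\bf 9} (1959), 595--622.

\bibitem{Her} I. N. Herstein, {\em Notes from a Ring Theory Conference}, CBMS Regional Conference Series in Mathematics 9, Amer. Math. Soc., 1971.

\bibitem{Kap} I. Kaplansky, ``Problems in the theory of rings'' revisited, {\em Amer. Math. Monthly} {\bf 77} (1970), 445--454.

\bibitem{KLM} P. H. Kropholler, P. A. Linnell and J. A. Moody, Applications of a new $K$-theoretic theorem to soluble group rings, {\em Proc. Amer. Math. Soc.} {\bf 104} (1988), 675--684.

\bibitem{Lin} P. A. Linnell, Noncommutative localization in group rings, arXiv:math/0311071.

\bibitem{LLS} P. A. Linnell, W. L\"uck and T. Schick, The Ore condition, affiliated operators, and the lamplighter group, arXiv:math/0202027.

\bibitem{Neu} B. H. Neumann, On ordered division rings, {\em Trans. Amer. Math. Soc.} {\bf 66} (1949), 202--252.

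\bibitem{OO} A. Yu. Olshanskii and D. V. Osin, Large groups and their periodic quotients, {\em Proc. Amer. Math. Soc.} {\bf 136} (2008), 753--759.

\bibitem{Os06} D. V. Osin, Elementary subgroups of relatively hyperbolic groups and bounded generation, {\em Internat. J. Algebra Comput.} {\bf 16} (2006), 99--118.

\bibitem{Os07} D. V. Osin, Peripheral fillings of relatively hyperbolic groups, {\em Invent. Math.} {\bf 167} (2007), 295--326.

\bibitem{Serre} J.-P. Serre, {\em Trees}, Springer, 1980.

\bibitem{Wise} D. T. Wise, {\em The Structure of Groups with a Quasiconvex Hierarchy}, Annals of Mathematics Studies 209, Princeton University Press, 2021.

\end{thebibliography}

\end{document}
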